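\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\fV}{\mathfrak V}
\newcommand{\fW}{\mathfrak W}
\newcommand{\lc}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\qc}{{q_\circ}}
\newcommand{\inn}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Elementary bounds for Stein's square function]
{An elementary proof of the Lee--Rogers--Seeger bounds for Stein's square function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, self-contained proof that Stein's square function satisfies
the sharp $L^p(\R^d)$ bounds for $p\ge 2+4/d$, and of the weighted norm
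inequality behind them. The original argument of Lee, Rogers and Seeger quotes
Tao's bilinear restriction theorem. We derive that estimate from stationary
phase and H\"ormander's $L^2$ theorem, without wave packets or induction on
scales.
\end{abstract}

\maketitle

\section{Introduction}

For a Schwartz function $f$ on $\R^d$, let $\cR^\alpha_tf$ be the
Bochner--Riesz mean whose Fourier transform is
$(1-|\xi|^2/t^2)_+^\alpha\widehat f(\xi)$. Stein's square function
\cite{St},
\[
G^\alpha f(x)=\Big(\int_0^\infty|\partial_t\cR^\alpha_tf(x)|^2\,t\,dt\Big)^{1/2},
\]
controls the maximal Bochner--Riesz operator and general classes of radial
multipliers. For $p>2$ it can be bounded on $L^p$ only if
$\alpha>\max\{1/2,\,d(1/2-1/p)\}$. Carbery \cite{Ca} showed that this condition
suffices in the plane. In higher dimensions Christ \cite{Ch} and Seeger
\cite{Se} did so for $p>\frac{2(d+1)}{d-1}$, and Lee, Rogers and Seeger
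\cite{LRS} went beyond the Stein--Tomas exponent with the following theorem.

\begin{theorem}\label{main}
If $d\ge2$, $\frac{2(d+2)}d\le p<\infty$ and $\alpha>d(\frac12-\frac1p)$, then
\[\|G^\alpha f\|_p\lc\|f\|_p.\]
\end{theorem}

The proof in \cite{LRS} starts from Tao's bilinear restriction theorem
\cite{Ta}. That theorem, which builds on work of Wolff \cite{Wo}, was proved
with wave packets, incidence estimates for tubes and induction on scales.
Larger ranges of $p$ were later reached with heavier tools: multilinear
restriction in \cite{Le18}, and polynomial partitioning in \cite{GJW},
\cite{GOW}. Recently OpenAI \cite{OAI} announced a proof of the local smoothing
conjecture in all dimensions (see also \cite{Wa}), from which the whole
conjectured range would follow.

Our aim is to prove Theorem \ref{main} with none of this machinery. We quote
only textbook results: stationary phase, H\"ormander's $L^2$ theorem for
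oscillatory integrals, interpolation, and the classical weighted inequalities
for the Hardy--Littlewood and Littlewood--Paley operators. No restriction or
Kakeya estimate is assumed.

\subsubsection*{\bf Weighted norm inequalities}
As in \cite{LRS}, the $L^p$ bound comes from a weighted $L^2$ bound. The next
statement is \cite[Theorem 1.3]{LRS}, with a different weight operator and with
the exponent $q=\frac{d+2}2$ included.

\begin{theorem}\label{weighted}
For $d\ge2$ and $1<q\le\frac{d+2}2$ there is an operator $\fV_q$ on weights,
with $\|\fV_qw\|_r\lc\|w\|_r$ for $q<r\le\infty$, such that for
$0\le w\in L^q+L^\infty$
\begin{align}
\int|G^\alpha f|^2\,w&\lc\int|f|^2\,\fV_qw,&&\alpha>\frac d{2q},\label{wG}\\
\int\sup_{t>0}|\cR^\lambda_tf|^2\,w&\lc\int|f|^2\,\fV_qw,&&\lambda>\frac{d-q}{2q}.\label{wR}
\end{align}
\end{theorem}

\subsubsection*{\bf The method}
The main simplification is a direct proof of Tao's estimate. Let $u,v$ be
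Fourier extensions from separated caps. To bound $\int_X|uv|$ we follow Tomas
\cite{To}: we apply the $TT^*$ argument to $u$ and split the resulting kernel
into a near and a far part. Two observations then give the sharp exponent.
First, by symmetry we may assume $|v|\le|u|$ on $X$. The near part is then
controlled by the quantity being estimated, and can be absorbed. Second, the
far part is an integral in two spatial variables and two frequency variables of
$v$. If each spatial variable is grouped with the frequency variable belonging
to the {\it other} copy of $v$, it becomes a nondegenerate oscillatory integral
form on $\R^{2d-1}$. To our knowledge this argument is new, although the use of
the $L^2$ theorem in a space of higher dimension recalls H\"ormander's treatment
of the planar case \cite{Ho}.

The passage from the bilinear estimate to $G^\alpha$ follows the plan of
\cite{LRS}. In particular, we take from that paper the idea that a pair of
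nearby sectors sees only a thin plate of the spectrum of the weight, and the
count of the overlap of these plates. We shorten the passage in three ways.
We apply the bilinear estimate to one sphere at a time, so the $t$-interval
need not be subdivided. We decompose the weight down to the lowest relevant
frequency, so no Nikodym maximal theorem is needed (in effect this incorporates
the Fourier proof of C\'ordoba's $L^2$ bound, cf.\ \cite{Co}, \cite{Bo}). Finally,
we work at the single exponent $q=\frac{d+2}2$ and interpolate with $q=1$,
which removes the Hardy space estimates.

\subsubsection*{Remark}
We allow a loss of $\delta^{-\eps}$ for multipliers on annuli of width
$\delta$, which costs nothing in Theorems \ref{main} and \ref{weighted}. The
lossless refinements in \cite{LRS}, used there for endpoint estimates for
dispersive equations, are not reproved here.

\subsubsection*{This paper}
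In \S\ref{thin} we reduce both theorems to an inequality for thin annuli and
construct the weight operator. The bilinear estimate is proved in
\S\ref{bil}, and the inequality for thin annuli in \S\ref{pf}.

\subsubsection*{Notation}
Throughout, $\qc=\frac{d+2}2$ and $c=10^{-3}$; note that $2\le\qc\le d$. We
write $A\lc B$ for $A\le CB$, where $C$ may depend on $d$ and on the exponents.
The Hardy--Littlewood maximal operator is $M$, the operator with Fourier
multiplier $m$ is $m(D)$, and the {\it spectrum} of a function is the support
of its Fourier transform. We fix an even $\chi\in C_c^\infty(-2,2)$ equal to
$1$ on $[-1,1]$, and put $\chi_1(s)=\chi(s)-\chi(2s)$. The parameters $\delta$
and $\rho$ are always powers of two.

\section{A weighted inequality for thin annuli}\label{thin}

Let $\delta\le1/2$, and let $m$ be a smooth function supported in
$[1-\delta,1+\delta]$ with $|m^{(\nu)}|\le\delta^{-\nu}$ for $0\le\nu\le d+1$.
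Put $S_t=m(|D|/t)$.

\begin{theorem}\label{annuli}
There is an operator $\fW$, independent of $\delta$ and $m$, which is bounded
on $L^r$ for $\qc\le r\le\infty$, commutes with dyadic dilations and satisfies
$\fW w\ge Mw$, such that for $f\in L^2$, $0\le w\in L^1+L^\infty$ and $\eps>0$
\begin{align}
\int_1^2\!\!\int|S_tf|^2\,w\,dx\,dt&\lc\delta^{2-d}\int|f|^2\,Mw,\label{easy}\\
\int_1^2\!\!\int|S_tf|^2\,w\,dx\,dt&\lc\delta^{2-d/\qc-\eps}\int|f|^2\,\fW w.\label{hard}
\end{align}
\end{theorem}

\begin{proof}[Deduction of Theorems \ref{weighted} and \ref{main}]
Define $\vartheta\in(0,1]$ by $1/q=1-\vartheta+\vartheta/\qc$ and set
\[
U=\big(M[w^q]\big)^{1-\vartheta}\big(\fW[w^{q/\qc}]\big)^{\vartheta},
\qquad \fV_qw=\big(M[U^q]\big)^{1/q}.
\]
H\"older's inequality gives $\|\fV_qw\|_r\lc\|U\|_r\lc\|w\|_r$ for
$q<r\le\infty$. Since $w=(w^q)^{1-\vartheta}(w^{q/\qc})^\vartheta$, we have
$w\le U\le\fV_qw$ and $Mw\le\fV_qw$ almost everywhere. Apply \eqref{easy} to
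$w^q$ and \eqref{hard} to $w^{q/\qc}$. Interpolation with change of measure
\cite{SW}, followed by a dyadic dilation, gives for every $k\in\Z$
\begin{equation}\label{onescale}
\int_{2^k}^{2^{k+1}}\!\!\int|S_tf|^2\,w\,dx\,\frac{dt}t\lc\delta^{2-d/q-\eps}\int|f|^2\,U.
\end{equation}

Unless it is identically infinite, $\fV_qw$ is an $A_1$ weight with constant
depending only on $d$ and $q$ (the Coifman--Rochberg theorem). The weighted
Littlewood--Paley inequalities therefore give, for $P\in C^\infty_c(\R^d)$ with
$P(0)=0$,
\begin{equation}\label{LP}
\int\Big(\sum_{k\in\Z}|P(2^{-k}D)f|^2+\int_0^\infty|P(D/t)f|^2\frac{dt}t\Big)\fV_qw
\lc\int|f|^2\,\fV_qw;
\end{equation}
see \cite{GR} for both facts. If $P=1$ for $1/2\le|\xi|\le3$, then $f$ may be
replaced by $P(2^{-k}D)f$ in \eqref{onescale}. Summing in $k$, we get
\begin{equation}\label{allscales}
\int_0^\infty\!\!\int|S_tf|^2\,w\,dx\,\frac{dt}t\lc\delta^{2-d/q-\eps}\int|f|^2\,\fV_qw.
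\end{equation}

With $s=|\xi|/t$, the multiplier of $t\partial_t\cR^\alpha_t$ is
$2\alpha s^2(1-s^2)_+^{\alpha-1}$. The cutoffs $\chi_1(2(1-s)/\delta)$ split it
into a function $P(\xi/t)$ as in \eqref{LP} and a sum
$\sum_{\delta\le1/2}\delta^{\alpha-1}m_\delta(s)$, where each $m_\delta$ is a
bounded multiple of a function $m$ as above. By \eqref{LP}, \eqref{allscales}
and Minkowski's inequality, \eqref{wG} holds as soon as
$\sum_\delta\delta^{\alpha-d/(2q)-\eps/2}<\infty$.

For \eqref{wR}, split $(1-s^2)^\lambda_+$ in the same way. The maximal function
of the smooth part is $\lc Mf$, and $\int(Mf)^2w\lc\int|f|^2Mw$ by \cite{FS}.
For the other parts use
\[
\sup_{t>0}|S_tf|^2\le\frac2\delta\int_0^\infty|S_tf|\,|\delta t\partial_tS_tf|\,\frac{dt}t .
\]
The operator $\delta t\partial_tS_t$ has the same form as $S_t$. Hence the
Schwarz inequality and \eqref{allscales} lead to the series
$\sum_\delta\delta^{\lambda+1/2-d/(2q)-\eps/2}$, which converges for small
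$\eps$.

Finally, let $p,\alpha$ be as in Theorem \ref{main} and put $r=(p/2)'$. Then
$1<r\le\qc$ and $\alpha>d/(2r)$, so there is $q\in(1,r)$ with $\alpha>d/(2q)$.
By \eqref{wG}, $\int|G^\alpha f|^2w\lc\|f\|_p^2\|w\|_r$, and Theorem
\ref{main} follows by duality.
\end{proof}

\subsection*{Definition of $\fW$}
For a positive definite symmetric matrix $L$ put
\[\omega_L(x)=\det L\;(1+|Lx|)^{-d-1}.\]
Given $\delta<\rho\le1$, let
\begin{equation}\label{sigma}
\sigma=\max\{\rho,\,\delta/\rho\},\quad\text{so that}\quad
\delta^{1/2}\le\sigma\le1\ \text{ and }\ \delta\le\rho\sigma .
\end{equation}
Let $\Theta_\sigma$ be a maximal $c\sigma$-separated subset of $S^{d-1}$. For
$\theta\in\Theta_\sigma$, let $L_\theta$ act as multiplication by $\delta$ on
$\R\theta$ and by $\delta/\sigma$ on $\theta^\perp$. Thus $\omega_{L_\theta}$ is
adapted to a tube of length $1/\delta$ and width $\sigma/\delta$, and
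\begin{equation}\label{Lnorm}
\det L_\theta=\delta^d\sigma^{1-d},\qquad \|L_\theta\|=\delta/\sigma\le\delta^{1/2}\le\sigma .
\end{equation}
Suppressing the dependence on $\delta$, we define
\[
\pi_{\rho,\theta}(\zeta)=\chi_1\Big(\frac{|\zeta|}\rho\Big)
\chi\Big(\frac{\inn\zeta\theta}{20\rho\sigma}\Big),\qquad
V^k_{\rho,\theta}w=\big(\omega_{2^kL_\theta}*|\pi_{\rho,\theta}(2^{-k}D)w|^{\qc}\big)^{1/\qc},
\]
and
\begin{equation}\label{defW}
\fW w=Mw+\sum_{\delta\le1/2}(\log\tfrac1\delta)^{-3}\sum_{\delta<\rho\le1}
\sigma^{(d-2)/\qc}\sup_{k\in\Z,\ \theta\in\Theta_\sigma}V^k_{\rho,\theta}w .
\end{equation}
This operator commutes with dyadic dilations.

\subsection*{Boundedness of $\fW$}
Fix $\delta$ and $\rho$. The convolution kernels of the operators
$\pi_{\rho,\theta}(2^{-k}D)$ are uniformly bounded in $L^1$. If
$\pi_{\rho,\theta}(2^{-k}\zeta)\ne0$, then $2^k\rho\approx|\zeta|$ and
$|\inn\zeta\theta|\lc\sigma|\zeta|$. For a given $\zeta$ this holds for
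$O(\sigma^{2-d})$ pairs $(k,\theta)$. By Plancherel's theorem and interpolation
with $L^\infty$,
\[
\Big(\sum_{k,\theta}\|\pi_{\rho,\theta}(2^{-k}D)w\|_r^r\Big)^{1/r}
\lc\sigma^{(2-d)/r}\|w\|_r,\qquad 2\le r\le\infty .
\]
For $r\ge\qc$, Young's inequality gives
$\|V^k_{\rho,\theta}w\|_r\lc\|\pi_{\rho,\theta}(2^{-k}D)w\|_r$. Replacing the
supremum in \eqref{defW} by an $\ell^r$ norm, we see that each term of the inner
sum has $L^r$ norm $\lc\|w\|_r$. There are $\log_2\frac1\delta$ such terms, so
$\fW$ is bounded on $L^r$.

\subsection*{A weighted Plancherel inequality}
Call $W\ge0$ {\it $L$-moderate} if
\[W(x+y)\le(1+|Ly|)^{d+1}W(x)\quad\text{for all $x,y$.}\]
Examples are $(\omega_L*g)^a$ with $g\ge0$ and $0<a\le1$. The following
standard fact takes the place of the lemma of Carleson used in \cite{LRS}.

\begin{lemma}\label{planch}
Let $\mu$ be a multiplier with values in a Hilbert space $H$ such that
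$\|\partial_\xi^\gamma[\mu(L\xi)]\|_H\lc1$ for $|\gamma|\le d+1$. If $W$ is
$L$-moderate, then
\[\int\|\mu(D)f(x)\|_H^2\,W(x)\,dx\lc\int|f|^2\,W .\]
\end{lemma}

\begin{proof}
By a linear change of variables we may take $L=I$. Let $f_n$ be the restriction
of $f$ to the unit cube centered at $n\in\Z^d$. The Schwarz inequality and
$W(x)\le(1+|x-n|)^{d+1}W(n)$ give
\[
\|\mu(D)f(x)\|_H^2\,W(x)\lc\sum_nW(n)\,(1+|x-n|)^{2d+2}\|\mu(D)f_n(x)\|_H^2 .
\]
By Plancherel's theorem and the Leibniz rule, the $n$th term has integral
$\lc W(n)\|f_n\|_2^2\lc\int|f_n|^2W$.
\end{proof}

\section{The bilinear adjoint restriction estimate}\label{bil}

We shall use the following classical result.

\medskip
\noindent{\bf H\"ormander's $L^2$ theorem} (\cite{Ho}, \cite[\S2.1]{So}).
{\it Let $b\in C_c^\infty(\R^n\times\R^n)$. Let $\Phi$ be real and smooth, with
$|\det\partial_Y\partial_Z\Phi|\ge c_0>0$, on a neighborhood of the support of
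$b$. Then for $s\ge1$
\[
\Big|\iint e^{is\Phi(Y,Z)}b(Y,Z)F_1(Y)F_2(Z)\,dY\,dZ\Big|\le Cs^{-n/2}\|F_1\|_2\|F_2\|_2 .
\]
The constant $C$ is uniform when the support and the neighborhood are of fixed
size, $c_0$ is fixed, and finitely many derivatives of $\Phi$ and $b$ stay
bounded.}
\medskip

Let $\psi$ be a smooth real function on the ball $B(0,2)\subset\R^{d-1}$ whose
Hessian satisfies $\|\psi''-I\|\le1/100$. Write $x=(x',x_d)$ and
\[
\Gamma(\xi)=(\xi,\psi(\xi)),\qquad Eg(x)=\int e^{i\inn x{\Gamma(\xi)}}g(\xi)\,d\xi .
\]

\begin{proposition}[Tao \cite{Ta}]\label{tao}
Let $1<q<\qc$ and let $g_\pm\in L^2$ be supported in $B(\pm e_1,1/4)$. Then
\[\|Eg_+\,Eg_-\|_{q'}\lc\|g_+\|_2\|g_-\|_2 .\]
The constant depends on $\psi$ only through bounds for finitely many
derivatives.
\end{proposition}

\begin{proof}
Normalize $\|g_\pm\|_2=1$ and put $u=Eg_+$, $v=Eg_-$, so that $|u|,|v|\lc1$. It
suffices to prove that for bounded measurable sets $X$
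\begin{equation}\label{rwt}
\Lambda:=\int_X|uv|\lc\big(|X|\log(2+|X|)\big)^{1/\qc}.
\end{equation}
Indeed, together with $\Lambda\lc|X|$ this gives $\Lambda\lc|X|^{1/q}$, so that
$uv$ is in weak $L^{q'}$ for every $q\in(1,\qc)$. Since this range is open, the
proposition follows.

Split $X$ according to which of $|u|$, $|v|$ is larger. The two cases are
symmetric, so we assume that $|v|\le|u|$ on $X$. Choose $h$ with $|h|\le1_X$ and
$\Lambda=\int\bar u\,vh$. Our assumption gives
\begin{equation}\label{absorb}
\|vh\|_2^2\le\int_X|v|^2\le\Lambda .
\end{equation}
Let $a\ge0$ be smooth, equal to $1$ on $B(e_1,1/4)$ and supported in
$B(e_1,1/3)$. Put $K=Ea$, and for a kernel $N$ write
\[Q(N)=\iint N(x-y)\,(vh)(y)\,\overline{(vh)(x)}\,dx\,dy .\]
Since $\Lambda=\int\overline{g_+(\xi)}\,\widehat{vh}(\Gamma(\xi))\,d\xi$, the
Schwarz inequality yields
\[\Lambda^2\le\int a(\xi)\,|\widehat{vh}(\Gamma(\xi))|^2\,d\xi=Q(K).\]
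For $R\ge1$, to be chosen later, we decompose
\[K(x)=K(x)\chi(x_d/R)+\sum_{s=2R,\,4R,\dots}K(x)\chi_1(x_d/s).\]

\subsubsection*{The near part}
The Fourier transform of the first term at $(\xi,\tau)$ is
\[(2\pi)^{d-1}a(\xi)\,R\,\widehat\chi\big(R(\tau-\psi(\xi))\big)=O(R).\]
By Plancherel's theorem and \eqref{absorb}, this term contributes
$O(R\Lambda)$ to $Q(K)$.

\subsubsection*{The far part}
Let $\xi(z)$ be the solution of $z'+z_d\nabla\psi(\xi)=0$, where it exists, and
let $\phi(z)=\inn z{\Gamma(\xi(z))}$. Stationary phase \cite[\S1.1]{So} gives
\[
K(x)\chi_1(x_d/s)=K_s(x)+\widetilde K_s(x),\qquad
K_s(sz)=s^{-(d-1)/2}e^{is\phi(z)}b_s(z),
\]
where $\|\widetilde K_s\|_1\lc s^{-1}$. The functions $b_s$ are smooth,
uniformly in $s$, and are supported in the bounded set where
$1/2\le|z_d|\le2$ and $\xi(z)\in B(e_1,2/5)$. By \eqref{absorb}, the errors
$\widetilde K_s$ contribute $O(\Lambda)$ in total. The bound for
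$\|K_s\|_\infty$ gives
\begin{equation}\label{trivial}
|Q(K_s)|\lc s^{-(d-1)/2}|X|^2,
\end{equation}
and the heart of the proof is the estimate
\begin{equation}\label{key}
|Q(K_s)|\lc s^{-(d-2)/2}|X| .
\end{equation}

To prove it, insert the definition of $v$ twice and dilate $x$ and $y$ by $s$.
We obtain
\begin{multline}\label{regroup}
Q(K_s)=s^{2d-\frac{d-1}2}\iiiint e^{is\Phi(x,\eta;y,\zeta)}\,b_s(x-y)\\
\times\big[\,\overline{h(sx)}\,g_-(\eta)\big]\big[h(sy)\,\overline{g_-(\zeta)}\,\big]
\,dx\,d\eta\,dy\,d\zeta,
\end{multline}
where
\[\Phi(x,\eta;y,\zeta)=\phi(x-y)+\inn y{\Gamma(\eta)}-\inn x{\Gamma(\zeta)} .\]
We regard this as a bilinear form in the two brackets, which are functions of
$(x,\eta)\in\R^{2d-1}$ and $(y,\zeta)\in\R^{2d-1}$.

Write $z=x-y$, $\xi=\xi(z)$, $A=(z_d\psi''(\xi))^{-1}$ and
$\nu_\xi=\nabla\psi(\xi)$, and define $\nu_\eta$, $\nu_\zeta$ likewise. We have
$\nabla\phi(z)=\Gamma(\xi)$, and differentiating the equation for $\xi(z)$ gives
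$d\xi=-A(dz'+\nu_\xi\,dz_d)$. So the mixed Hessian of $\Phi$, with rows
$(x',x_d,\eta)$ and columns $(y',y_d,\zeta)$, is
\[
\begin{pmatrix}
A&A\nu_\xi&-I\\
\nu_\xi^TA&\nu_\xi^TA\nu_\xi&-\nu_\zeta^T\\
I&\nu_\eta&0
\end{pmatrix}.
\]
Subtract $\nu_\zeta^T$ times the first block row from the second row. Then
subtract the first block column times $\nu_\eta$ from the second column. This
shows that the determinant is
\begin{equation}\label{det}
\pm\inn{A(\nu_\xi-\nu_\eta)}{\nu_\xi-\nu_\zeta}.
\end{equation}
For $\xi\in B(e_1,1/2)$ and $\eta,\zeta\in B(-e_1,1/2)$, the vectors $\xi-\eta$
and $\xi-\zeta$ lie in $B(2e_1,1)$. They therefore have length at least $1$ and
make an angle of at most $\pi/3$. As $\|\psi''-I\|\le1/100$, the modulus of
\eqref{det} is at least $1/(4|z_d|)$, which is bounded below.

Now cut the $x$ and $y$ integrations in \eqref{regroup} into unit cubes. Each
cube interacts with $O(1)$ others. Translating $x$ and $y$ by a common vector
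$x_0$ adds $\inn{x_0}{\Gamma(\eta)-\Gamma(\zeta)}$ to $\Phi$, and the resulting
unimodular factors can be put into the brackets. Hence, after inserting smooth
cutoffs in all four variables, H\"ormander's theorem with $n=2d-1$ applies
uniformly to every pair of cubes. Summing with the Schwarz inequality, we get
\[
|Q(K_s)|\lc s^{2d-\frac{d-1}2-\frac{2d-1}2}\|h(s\,\cdot)\|_2^2\,\|g_-\|_2^2
=s^{-(d-2)/2}\|h\|_2^2,
\]
which proves \eqref{key}.

\subsubsection*{Conclusion}
Use \eqref{key} for $s\le(2+|X|)^2$ and \eqref{trivial} for larger $s$. We find
that for all $R\ge1$
\[
\Lambda^2\le CR\Lambda+CR^{-(d-2)/2}|X|\log(2+|X|).
\]
If $\Lambda\ge2C$, take $R=\Lambda/(2C)$ and absorb the first term. This gives
$\Lambda^{(d+2)/2}\lc|X|\log(2+|X|)$, which is \eqref{rwt}. If $\Lambda<2C$,
then $\Lambda^{\qc}\lc\Lambda\lc|X|$.
\end{proof}

\subsubsection*{Remark}
The nonvanishing of \eqref{det} is the familiar separation condition of bilinear
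restriction theory, cf.\ \cite{Le06}, \cite{Va}. For $d\ge3$ the bounds
\eqref{key} sum without a logarithm, so the proof also gives
$uv\in L^{(d+2)/d,\infty}$. For the strong endpoint on the paraboloid see the
preprint \cite{JL}.

\medskip
We need the estimate for neighborhoods of small spherical caps. It follows by
the usual parabolic rescaling \cite{TVV}.

\begin{corollary}\label{caps}
Let $1<q<\qc$, $1\le t\le2$ and $\theta_\pm\in S^{d-1}$, and suppose that
$\kappa=\frac12|\theta_+-\theta_-|$ lies in $(0,1/100]$. If $u_\pm\in L^2$ have
spectrum in the sets where $|\xi-t\theta_\pm|<\kappa/4$ and
$\big||\xi|-t\big|\lc\delta$, then
\[\|u_+u_-\|_{q'}\lc\delta\,\kappa^{\frac{d+1}q-2}\|u_+\|_2\|u_-\|_2 .\]
\end{corollary}

\begin{proof}
After a dilation and an orthogonal transformation, $t=1$ and
$\theta_\pm=(\pm\kappa e_1,-\sqrt{1-\kappa^2})$. The function
$\psi(\eta)=\kappa^{-2}(1-\sqrt{1-\kappa^2|\eta|^2})$ satisfies our hypotheses,
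with derivatives bounded uniformly in $\kappa$. Put
\[g_{\pm,\tau}(\eta)=\widehat{u_\pm}\big(\kappa\eta,\,-1+\kappa^2(\psi(\eta)+\tau)\big).\]
This vanishes unless $\eta\in B(\pm e_1,1/4)$ and $|\tau|\lc\delta\kappa^{-2}$.
By Fourier inversion, the Schwarz inequality and Plancherel's theorem,
\begin{gather*}
|u_\pm(x)|\le\kappa^{d+1}\int|Eg_{\pm,\tau}(\kappa x',\kappa^2x_d)|\,d\tau,\\
\int\|g_{\pm,\tau}\|_2\,d\tau\lc(\delta\kappa^{-2})^{1/2}\kappa^{-(d+1)/2}\|u_\pm\|_2 .
\end{gather*}
Minkowski's inequality and Proposition \ref{tao} now give the constant
$\kappa^{2(d+1)}\kappa^{-(d+1)/q'}\delta\kappa^{-2}\kappa^{-(d+1)}
=\delta\kappa^{(d+1)/q-2}$.
\end{proof}

\section{Proof of the weighted inequality}\label{pf}

We now prove \eqref{easy} and \eqref{hard}. Fix a Schwartz function
$\varphi\ge0$ with spectrum in $B(0,c)$, such that $\varphi(0)>0$ and
$\int\varphi^3=1$.

\subsection*{Some reductions}
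By a finite partition of unity on $\{1/2\le|\xi|\le3\}$ we may replace $S_tf$ by
\[F_t=S_t\beta(D)f,\]
where $\beta$ is smooth and supported in a ball of radius $c$ centered in this
annulus. For fixed $\xi$, the function $t\mapsto m(|\xi|/t)$ on $[1,2]$ is
supported in a set of measure $O(\delta)$. So Lemma \ref{planch} applies to the
multiplier $\delta^{-1/2}m(|\xi|/t)\beta(\xi)$, with $H=L^2[1,2]$ and
$L=\delta I$. It gives
\begin{equation}\label{low}
\int_1^2\!\!\int|F_t|^2\,(\omega_{\delta I}*w)\,dx\,dt
\lc\delta\int|f|^2\,(\omega_{\delta I}*w)\lc\delta\int|f|^2\,Mw .
\end{equation}
The spectrum of $\varphi(\delta(\cdot-y))F_t$ has measure $O(\delta)$, so
Bernstein's inequality gives
\[
|F_t(y)|^2\lc\delta\,\|\varphi(\delta(\cdot-y))F_t\|_2^2
\lc\delta^{1-d}\,\omega_{\delta I}*|F_t|^2(y).
\]
Together with \eqref{low}, this proves \eqref{easy}.

For \eqref{hard}, note that $|F_t|^2$ has spectrum in $\{|\zeta|\le2c\}$. Hence in
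$\int|F_t|^2w$ we may replace $w$ by
\[
\chi(|D|/\delta)w+\sum_{\delta<\rho\le4c}w_\rho,\qquad w_\rho=\chi_1(|D|/\rho)w .
\]
The first term is $O(\omega_{\delta I}*w)$ and is handled by \eqref{low}. For the
others we have the following estimate, with $\sigma$ as in \eqref{sigma}.

\begin{proposition}\label{piece}
Let $1<q<\qc$ and $\delta<\rho\le4c$. Then
\[
\int_1^2\Big|\int|F_t|^2\,w_\rho\,dx\Big|\,dt
\lc\delta\Big(\frac{\sigma^2}\delta\Big)^{\frac dq-1}
\int|f|^2\sup_{\theta\in\Theta_\sigma}V^0_{\rho,\theta}w .
\]
\end{proposition}

Since $\frac{2d}q-2\ge\frac{2d}\qc-2=\frac{d-2}\qc$, the factor in front of the
last integral is at most $\delta^{2-d/q}\sigma^{(d-2)/\qc}$. Summing in $\rho$ and
recalling \eqref{defW}, we obtain
\[
\int_1^2\!\!\int|F_t|^2\,w\,dx\,dt\lc\delta^{2-d/q}(\log\tfrac1\delta)^3\int|f|^2\,\fW w .
\]
Taking $q$ close to $\qc$ gives \eqref{hard}. It remains to prove the
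proposition.

\subsection*{Proof of Proposition \ref{piece}}
Write $\beta=\sum_{\theta\in\Theta_\sigma}\beta_\theta$, where $\beta_\theta$ is
supported in $\{|\xi/|\xi|-\theta|\le2c\sigma\}$ and
$|\partial^\gamma\beta_\theta|\lc\sigma^{-|\gamma|}$. Put
$f_\theta=\beta_\theta(D)f$ and $V_\theta=V^0_{\rho,\theta}w$. The weight
$V_\theta$ is $L_\theta$-moderate. On the spectrum of $S_tf_\theta$ we have
\begin{equation}\label{spec}
\big||\xi|-t\big|\le2\delta,\qquad|\xi-t\theta|\le2\delta+4c\sigma\le3\sigma .
\end{equation}
Fix $t\in[1,2]$ and $\theta,\theta'\in\Theta_\sigma$, and let $u=S_tf_\theta$,
$v=S_tf_{\theta'}$. We claim that $\int u\bar v\,w_\rho=0$ unless
$|\theta-\theta'|\le8\sigma$, and that
\begin{equation}\label{pair}
\Big|\int u\bar v\,w_\rho\Big|\lc\Big(\frac{\sigma^2}\delta\Big)^{\frac dq-1}
\int\big(|u|^2+|v|^2\big)\,V_\theta .
\end{equation}

\subsubsection*{Localization of the weight}
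Only those frequencies $\xi$ of $u$ and $\eta$ of $v$ contribute for which
$\zeta=\xi-\eta$ satisfies $\rho/2\le|\zeta|\le2\rho$. We may assume that such
a pair exists. By \eqref{spec}, any such pair satisfies
$|\theta-\theta'|\le8\sigma$ and $|\xi+\eta-2t\theta|\le8\sigma$, as well as
\[|\inn\zeta{\xi+\eta}|=\big||\xi|^2-|\eta|^2\big|\le24\delta\le24\rho\sigma .\]
It follows that $|\inn\zeta\theta|\le20\rho\sigma$. We may therefore replace
$w_\rho$ in \eqref{pair} by
\[\widetilde w=\pi_{\rho,\theta}(D)w .\]

\subsubsection*{The case $\rho<\delta^{1/2}$}
Here $\rho\sigma=\delta$, so the spectrum of $\widetilde w$ lies in
$L_\theta(B(0,42))$. Hence
$|\widetilde w|\lc\omega_{L_\theta}*|\widetilde w|\lc V_\theta$. This gives
\eqref{pair}, because $\sigma^2\ge\delta$ and $q<d$.

\subsubsection*{The case $\rho\ge\delta^{1/2}$}
Here $\sigma=\rho$ and $\delta\le\rho^2\le4c\rho$. By \eqref{spec}, the spectra
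of $u$ and $v$ lie within $12c\rho$ of $t\theta$ and $t\theta'$ respectively.
Thus $\kappa=\frac12|\theta-\theta'|$ satisfies
$\rho/10\le\kappa\le2\rho\le1/100$.

Put $\varphi_y(x)=\varphi(L_\theta(x-y))$. A frequency of $\varphi_y$ has length
at most $c\delta/\rho\le c\rho$, and its component along $\theta$ is at most
$c\delta$. Adding it to a frequency $\xi=t\theta+O(\rho)$ changes $|\xi|^2$ by
$O(\delta)$. Since $13c\rho<\kappa/4$, Corollary \ref{caps} applies to
$\varphi_yu$ and $\varphi_yv$. Also
$\|\varphi_y\widetilde w\|_q\lc(\det L_\theta)^{-1/q}V_\theta(y)$ by H\"older's
inequality, as $q<\qc$. Using $\det L_\theta\int\varphi_y(x)^3\,dy=1$, we get
\begin{align*}
\Big|\int u\bar v\,\widetilde w\Big|
&\le\det L_\theta\int\|\varphi_yu\cdot\varphi_yv\|_{q'}\|\varphi_y\widetilde w\|_q\,dy\\
&\lc\delta\rho^{\frac{d+1}q-2}(\det L_\theta)^{1-\frac1q}
\iint\varphi_y(x)^2\big(|u(x)|^2+|v(x)|^2\big)V_\theta(y)\,dx\,dy .
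\end{align*}
Since $V_\theta$ is $L_\theta$-moderate,
$\det L_\theta\int\varphi_y(x)^2V_\theta(y)\,dy\lc V_\theta(x)$. By
\eqref{Lnorm}, the remaining factor is
$\delta\rho^{(d+1)/q-2}(\det L_\theta)^{-1/q}=(\rho^2/\delta)^{d/q-1}$. This
proves \eqref{pair}.

\subsubsection*{Summation in $t$ and $\theta$}
Consider the $L^2[1,2]$-valued multiplier
\[
\mu(\xi)=\delta^{-1/2}\,m(|\xi|/t)\,\chi\Big(\frac{|\xi/|\xi|-\theta|}{10\sigma}\Big).
\]
It satisfies the hypothesis of Lemma \ref{planch} with $L=L_\theta$. Indeed, on
the support of $\mu(L_\theta\,\cdot)$ the gradient of $|L_\theta\xi|$ is
$L_\theta(\theta+O(\sigma))=O(\delta)$, and its higher derivatives are
$O(\|L_\theta\|^2)=O(\delta)$. Differentiating the angular cutoff costs
$\|L_\theta\|/\sigma\le1$. For $|\theta-\theta'|\le8\sigma$ this cutoff equals $1$
on the spectrum of $f_{\theta'}$, and therefore
\[
\int_1^2\!\!\int|S_tf_{\theta'}|^2\,V_\theta\,dx\,dt\lc\delta\int|f_{\theta'}|^2\,V,
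\qquad V=\sup_{\theta\in\Theta_\sigma}V_\theta .
\]
Each $\theta$ is within $8\sigma$ of only $O(1)$ points $\theta'$. So
\eqref{pair} yields
\[
\int_1^2\Big|\int|F_t|^2\,w_\rho\,dx\Big|\,dt
\lc\delta\Big(\frac{\sigma^2}\delta\Big)^{\frac dq-1}\int\sum_\theta|f_\theta|^2\,V .
\]
Finally, $V$ is $\sigma I$-moderate by \eqref{Lnorm}. Lemma \ref{planch},
applied to the $\ell^2$-valued multiplier $(\beta_\theta)_\theta$ with
$L=\sigma I$, bounds the last integral by $C\int|f|^2V$. This proves Proposition
\ref{piece}, and with it Theorems \ref{annuli}, \ref{weighted} and \ref{main}.
\qed

\end{document}
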